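\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\RR}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\lam}{\lambda}
\newcommand{\pa}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\LL}{\mathcal L}
\newcommand{\OO}{\mathcal O}
\newcommand{\NN}{\mathcal N}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\step}[2]{\medskip\noindent{\bf step #1} #2\medskip}
\newcommand{\pf}[1]{\medskip\noindent{\bf Proof of #1}\medskip}

\title[Uniqueness of strongly interacting bubbles]{Uniqueness and symmetry breaking for strongly interacting blow up bubbles of the mass critical NLS}
\author{Claude}
\date{Autonomous unpublished manuscript}

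\begin{document}

\begin{abstract}
For the cubic Schr\"odinger equation $i\pa_tu+\Delta u+|u|^2u=0$ in the plane, Martel and Rapha\"el constructed a solution made of $K$ ground states which concentrate in infinite time at the vertices of a regular polygon. Its pseudo conformal transform describes $K$ bubbles colliding at the rate $|\log|t||/|t|$. We prove that these solutions are unique, up to the symmetries of the flow, among zero energy or colliding $K$-bubbles in $H^1$ with the rotational symmetry of the polygon. No blow up speed and no rate of convergence are assumed. When neighboring bubbles differ by a phase $\theta$, we show that a collision exists if and only if $\cos\theta>0$, and that it is again unique. Without the rotational symmetry uniqueness fails, even among solutions which converge to one another faster than any power of $t$.
\end{abstract}

\maketitle

\section{Introduction}

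The subject of this paper is the focusing mass critical Schr\"odinger equation in dimension two:
\be\label{nls}
(NLS)\qquad i\pa_tu+\Delta u+|u|^2u=0,\qquad (t,x)\in[t_0,T)\times\RR^2 .
\ee
By a theorem of Merle \cite{M93}, there is only one way, up to symmetries, to blow up in finite time with the mass of one ground state. With the mass of $K\ge2$ ground states, Martel and Rapha\"el \cite{MR} found a new regime, in which $K$ bubbles collide and their interaction changes the blow up speed. Their construction is by compactness, and to our knowledge it has remained open whether it yields a unique object.

We show that it does in the class of solutions with $K$-fold rotational symmetry, and that it does not outside this class. We also give a necessary and sufficient condition on the phases of the bubbles for a symmetric collision to exist.

\subsection{One bubble}

The Cauchy problem for \eqref{nls} is locally well posed in $H^1$, and also in $H^{1/2}$ with persistence of regularity, see \cite{Caz}. We denote by $T$ the maximal time of existence. The mass and the energy
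$$M(u)=\int|u|^2,\qquad E(u)=\frac12\int|\nabla u|^2-\frac14\int|u|^4$$
are conserved. For solutions in $\Sigma=H^1\cap L^2(|x|^2dx)$, the quantities
$$\Var(u)=\int|x|^2|u|^2,\qquad D(u)=\Im\int\bar u\,x\cdot\nabla u,\qquad J(u)=\Im\int\bar u\,x^\perp\cdot\nabla u$$
satisfy
\be\label{virial}
\frac{d}{dt}\Var=4D,\qquad \frac{d}{dt}D=4E,\qquad\frac{d}{dt}J=0.
\ee
Let $R_\alpha$ be the rotation of angle $\alpha$. If $u$ is a solution, then so are
\be\label{group}
\frac{e^{i\gamma_0}}{\lam_0}\,u\Big(\frac{t-t_*}{\lam_0^2},\frac{R_{\alpha}x}{\lam_0}\Big),\qquad \lam_0>0,\quad \gamma_0,t_*,\alpha\in\RR,
\ee
and, for $u\in\Sigma$, the pseudo conformal transform
$$\mathcal Cu(t,x)=\frac1{|t|}e^{i\frac{|x|^2}{4t}}u\Big(-\frac1t,\frac{x}{|t|}\Big).$$
Note that $\mathcal C$ is an involution.

Let $Q$ be the positive radial solution in $H^1$ of $\Delta Q-Q+Q^3=0$, \cite{Kw}. If $M(v)\le M(Q)$ then $E(v)\ge0$, with equality only when $v=0$ or $v$ is $Q$ up to phase, scaling and translation, see \cite{W83,Caz}. Solutions with $M(u)<M(Q)$ are global. Merle's theorem states that $\mathcal C(e^{it}Q)$ is, up to symmetries, the only $H^1$ solution of mass $M(Q)$ which blows up in finite time. Rapha\"el and Szeftel \cite{RS} proved the corresponding result for an inhomogeneous nonlinearity by a dynamical method.

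\subsection{Several bubbles}

Merle \cite{M90} constructed solutions of mass $KM(Q)$ which blow up at $K$ distinct points. These bubbles interact weakly: each one follows the pseudo conformal law as if it were alone. Their uniqueness, and that of the related multi-solitons, is known under assumptions on the rate of convergence, see C\^ote and Friederich \cite{CF} and Cao, Su and Zhang \cite{CSZ}. The following regime is of a different kind.

\begin{theorem}[Martel, Rapha\"el \cite{MR}]\label{thMR}
Let $K\geq2$. There is a zero energy solution $u\in\mathcal C([0,+\infty),\Sigma)$ of \eqref{nls} such that, as $t\to+\infty$,
\be\label{MRlaw}
\Big\|u(t)-e^{i\gamma(t)}\sum_{k=0}^{K-1}\frac1{\lam(t)}Q\Big(\frac{\cdot-x_k(t)}{\lam(t)}\Big)\Big\|_{H^1}\to0,\qquad\lam(t)=\frac{1+o(1)}{\log t},
\ee
where the points $x_k(t)$ converge to the vertices of a regular polygon. The solution $\mathcal Cu$ concentrates all its mass at the origin as $t\uparrow0$, at the rate $|\log|t||/|t|$.
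\end{theorem}

The solution built in \cite{MR} is invariant under the rotation of angle $2\pi/K$. The construction has since been adapted to non critical powers \cite{Ng}, to the critical gKdV equation \cite{LY} and to fractional dispersion \cite{Zh}. These are existence results. Uniqueness in a strongly interacting regime is known for kink-antikink pairs \cite{JKL} and for two-bubble equivariant wave maps \cite{JL}, and the distance law for unstable gKdV two-solitons is derived in \cite{Je}. An added difficulty for \eqref{nls} is that the linearized flow around a single bubble already grows like $t^3$, whereas the interaction is of size $t^{-2}$ up to logarithms.

\subsection{Statement of the results}

We fix
$$K\ge2,\qquad\theta\in\tfrac{2\pi}K\mathbb Z,\qquad R=R_{2\pi/K},\qquad\kappa=2\sin(\pi/K).$$
A function is \emph{equivariant} if $u(Rx)=e^{i\theta}u(x)$. This property is preserved by the flow, by \eqref{group} and by $\mathcal C$. Let
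$$\mathcal Q_{\lam,X}(x)=\sum_{k=0}^{K-1}\frac{e^{ik\theta}}\lam Q\Big(\frac{x-R^kX}{\lam}\Big),\qquad\|f\|_\lam^2=\|f\|_{L^2}^2+\lam^2\|\nabla f\|_{L^2}^2 .$$
Borrowing a word from optics \cite{SSS}, we call \emph{necklace} an equivariant $H^1$ solution for which there exist $\lam(t)>0$, $X(t)\in\RR^2$ and $\gamma(t)\in\RR$ with
\be\label{necklace}
\frac{|X(t)|}{\lam(t)}\to+\infty,\qquad\big\|u(t)-e^{i\gamma(t)}\mathcal Q_{\lam(t),X(t)}\big\|_{\lam(t)}\to0\qquad\text{as }t\to T\le+\infty .
\ee
A necklace has mass $KM(Q)$. The definition is natural in view of the following variational fact.

\begin{proposition}[Minimal mass away from the center]\label{propvar}
Let $u$ be an equivariant $H^1$ solution with $M(u)\le KM(Q)$ and $\lam(t):=\|\nabla u(t)\|_{L^2}^{-1}\to0$ as $t\to T$. Assume that no bubble forms at the center of symmetry, in the sense that $\lam(t)u(t,\lam(t)\cdot)\rightharpoonup0$ in $L^2$. Then $u$ is a necklace.
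\end{proposition}

Our main result is the following classification.

\begin{theorem}[Existence and uniqueness of strongly interacting necklaces]\label{thmain}
\

\noindent{\em 1. Zero energy}: If $\cos\theta\le0$, every necklace has positive energy. If $\cos\theta>0$, there is a necklace $U\in\mathcal C([0,+\infty),\Sigma)$ with $E(U)=D(U)=J(U)=0$ and
\be\label{Ulaw}
\|U(t)-e^{i\gamma(t)}\mathcal Q_{\lam(t),X(t)}\|_{H^1}\to0,\qquad\lam(t)=\frac{1+o(1)}{\log t},\qquad X(t)\to\Big(\frac2\kappa,0\Big),
\ee
and every necklace with $E\le0$ is the image of $U$ by a symmetry \eqref{group}.

\noindent{\em 2. Collisions}: Let $u$ be a necklace, of any energy, with $T=0$. Then there is $X_0\in\RR^2$ such that $|u(t)|^2\rightharpoonup M(Q)\sum_k\delta_{R^kX_0}$ as $t\uparrow 0$. We have $X_0=0$ if and only if $\cos\theta>0$ and $u=\mathcal Cv$, where $v$ is the image of $U$ by a symmetry \eqref{group}. In this case $E(u)>0$ and
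\be\label{rate}
\|\nabla u(t)\|_{L^2}=\Big(\frac{KM(Q)}{\kappa\sqrt{2E(u)}}+o(1)\Big)\frac{|\log|t||}{|t|}.
\ee

\noindent{\em 3. Infinite time blow up}: Every necklace in $\Sigma$ with $T=+\infty$, $\lam(t)\to0$ and $X(t)=o(t)$ has zero energy, and hence is described by part 1.
\end{theorem}

For $\theta=0$, the solution of Theorem \ref{thMR} is therefore $U$, up to \eqref{group}. Our second result is that the symmetry assumption cannot be dropped.

\begin{theorem}[Symmetry breaking]\label{thbreak}
Let $K\ge2$ and $\theta=0$. There exist $t_0,A_0>0$ and pairwise distinct solutions $u_A\in\mathcal C([t_0,+\infty),\Sigma)$, $0<A\le A_0$, none of which is invariant under $R$, such that
$$\|u_A(t)-U(t)\|_{H^1}\lesssim e^{-t^{1/3}}.$$
In particular every $u_A$ has mass $KM(Q)$ and zero energy, and satisfies \eqref{MRlaw}.
\end{theorem}

\noindent{\bf Comments on the results}

\medskip
{\it 1. The set of collisions}: Since $\Var(\mathcal Cv(t))=t^2\Var(v)$, the scaling parameter of $v$ fixes the energy of $\mathcal Cv$. The collisions of a given energy are thus described by a phase, a rotation and the time translation of $v$. All of them have zero angular momentum, and none spirals.

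\medskip
{\it 2. Twisted necklaces}: In \cite{MR} all bubbles have the same phase. The solutions with $e^{i\theta}\ne1$, which require $K\geq5$, seem to be new. The rule that neighboring solitons attract when $\cos\theta>0$ is familiar in optics, see \cite{DK}. The non existence part may be compared with Banica's result \cite{Ba} on the Dirichlet half plane.

\medskip
{\it 3. The source of non uniqueness}: Families of solutions with the same asymptotics are known when the soliton is exponentially unstable, see \cite{DM,Co}. The ground state of \eqref{nls} has no such instability. In Theorem \ref{thbreak} it is the interaction which creates one, through the exchange of mass between neighbors. The solutions $u_A$ are not images of $U$ by any symmetry of \eqref{nls}: translations and Galilean boosts would move the limiting polygon, and the other symmetries preserve the invariance under $R$.

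\medskip
{\it 4. What is not covered}: We do not classify the weakly interacting necklaces with $X_0\neq0$, nor the global necklaces of positive energy. We also do not know whether the non symmetric solutions of \eqref{MRlaw} form a finite dimensional family.

\medskip
{\it 5. Relation to earlier methods}: The multi-bubble ansatz, and the observation that the overlap of the bubbles drives their scale, are due to Martel and Rapha\"el \cite{MR}. From Rapha\"el and Szeftel \cite{RS} we take the plan of using the threshold conservation laws to derive the speed, and then comparing two solutions by a backward energy estimate, see also \cite{Ma}. The compactness argument comes from \cite{M90}, and the reduction to zero energy follows \cite{M93}. Symplectic modulation is used as in \cite{FGJS,HZ}. The final step, in which a time translation removes the last neutral mode of a reduced equation, is close to \cite{JKL}.

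\subsection{Strategy of the proof}

Let $z=\kappa|X|/\lam$ be the rescaled distance between neighbors, $G=z^{-1/2}e^{-z}$ the size of their interaction, and $s$ the rescaled time, $ds=dt/\lam^2$.

\step1{The speed.}

We write $u=e^{i\gamma}(P+\e)$, where the profile $P$ has exactly the mass of $u$ and carries a quadratic phase $b$ and a linear phase $\beta$. At zero energy, the conservation laws give $|b|+|\beta|+\|\e\|_\lam\lesssim\sqrt G$. The overlap of two bubbles is of size $zG$, and this leads to
$$z_s\approx bz,\qquad b_s\approx-a\,zG,\qquad a\text{ of the sign of }\cos\theta .$$
Thanks to the factor $z$, the force dominates all quadratic errors. No dispersive estimate is needed, and we obtain $\sqrt G\approx 1/(s\log s)$.

\step2{Backward energy estimate.}

The bubbles move and shrink at the rate $\sqrt G=o(1/s)$. The linearized energy is then almost conserved, with no virial correction. After adding to it a term linear in $\e$, we improve the bound on $\e$ to $s^{-2+\eta}$.

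\step3{Uniqueness.}

The conservation of $E$, $D$ and $J$ expresses $b$ and $\beta$ in terms of $\lam$ and $X$. What remains is a first order system, in which the growth due to the null space has disappeared. Its three constants of integration correspond to scaling, rotation and time translation. Once these are matched, a contraction argument applies.

\step4{Symmetry breaking.}

Without symmetry, the phase of a bubble is driven by its scale, the scale by $b$, and $b$ by its mass. The mass is in turn driven by the phase differences with the neighbors. The vector $\alpha_0$ of the phases thus satisfies
$$\pa_s^4\alpha_0\approx g^4\mathcal D\alpha_0,\qquad g\approx G^{1/4}=s^{-\frac12+o(1)},$$
where $\mathcal D\geq0$ is the Laplacian of the polygon. This system has solutions decaying like $\exp(-s^{1/2+o(1)})$. An invariant cone argument turns them into solutions of \eqref{nls}.

\medskip
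Section \ref{secmod} sets up the modulation theory. In section \ref{secspeed} we derive the speed, construct $U$ and reduce collisions to zero energy. Theorem \ref{thmain} is proved in section \ref{secuniq}, Theorem \ref{thbreak} in section \ref{secbreak}, and Proposition \ref{propvar} in Appendix A.

\medskip
\noindent{\bf Notations} We set $\la f,g\ra=\Re\int f\bar g$, $\Lambda=1+y\cdot\nabla$, $f(u)=|u|^2u$, $M_0=\int Q^2$ and $M_2=\int|y|^2Q^2$. Recall that $\int|\nabla Q|^2=\frac12\int Q^4=M_0$. The letter $\eta$ denotes an arbitrarily small positive number, which may change from line to line. Constants may depend on it.

Let $\mathcal Y$ be the space of smooth functions each of whose derivatives is $O((1+|y|)^Ce^{-|y|})$ for some $C$. Let
$$L(w_1+iw_2)=(-\Delta+1-3Q^2)w_1+i(-\Delta+1-Q^2)w_2,$$
and let $\rho\in\mathcal Y$ be the real radial solution of $L\rho=|y|^2Q/4$, so that $\la\rho,Q\ra=M_2/8$. The functions
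\begin{gather*}
Y_0=iQ,\qquad Y_1=-\Lambda Q,\qquad (Y_2,Y_3)=-\nabla Q,\\
Y_4=-\tfrac i4|y|^2Q,\qquad(Y_5,Y_6)=iyQ,\qquad Y_7=\rho
\end{gather*}
satisfy $LY_0=LY_2=LY_3=0$ and, see \cite{W85},
\be\label{null}
LY_1=-2iY_0,\qquad LY_4=-iY_1,\qquad L(Y_5,Y_6)=2i(Y_2,Y_3),\qquad LY_7=iY_4 .
\ee
The matrices $\la iY_j,Y_l\ra$ with $1\le j,l\le6$ and with $0\le j,l\le7$ are invertible. In the first one, the only non zero entries with $j>l$ are $\la iY_4,Y_1\ra=M_2/4$ and $\la iY_5,Y_2\ra=\la iY_6,Y_3\ra=-M_0/2$. Finally we recall from \cite{W85}, see also \cite{RS}, that for $\varphi=Q$ or $\varphi=\rho$ and all $w\in H^1$,
\be\label{coer0}
\la Lw,w\ra\ge c_0\|w\|_{H^1}^2-C\big(\la w,Q\ra^2+|\la w,yQ\ra|^2+\la w,|y|^2Q\ra^2+\la w,i\varphi\ra^2\big).
\ee

\section{Approximate necklaces and modulation equations}\label{secmod}

\subsection{The ansatz and its interactions}

Let $p=(\lam,X,b,\beta)\in\RR_+^*\times\RR^2\times\RR\times\RR^2$ and
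$$z=\frac{\kappa|X|}\lam,\qquad G=z^{-1/2}e^{-z},\qquad\nu=|b|+|\beta|.$$
We always assume that $z$ is large and $\nu$ is small. In this section $o(\cdot)$ refers to $z\to+\infty$. For $0\le k\le K-1$ let
$$T_kY(x)=\frac{e^{ik\theta}}{\lam}e^{i\beta\cdot y-ib|y|^2/4}\,Y(y),\qquad y=\frac{R^{-k}x-X}\lam .$$
We define
$$q_k=T_kQ,\qquad P=c\sum_kq_k,\qquad\text{with $c=c(p)>0$ such that }M(P)=KM_0 .$$
The function $P$ is equivariant. We differentiate with respect to $p$, at fixed $x$, along the scale invariant fields
$$\pa_1=\lam\pa_\lam,\qquad(\pa_2,\pa_3)=\lam\nabla_X,\qquad\pa_4=\pa_b,\qquad(\pa_5,\pa_6)=\nabla_\beta .$$
We also set $\pa_0P=iP$ and
$$Z_0=iP,\qquad Z_j=i\pa_jP\quad(1\le j\le6).$$
Let $S=\lam^2E+\frac12M$, so that
$$S'(v)=v-\lam^2\Delta v-\lam^2f(v),\qquad\LL:=S''(P)=1-\lam^2\Delta-\lam^2f'(P).$$
Remainders which are functions of $x$ are measured in the norm $\|\cdot\|_\lam$.

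The rescaled distance between the bubbles $k$ and $l$ is $z_{k-l}$, where
$$z_k=z\,\frac{|\sin(\pi k/K)|}{\sin(\pi/K)}.$$
Each bubble has $n_K$ nearest neighbors, with $n_2=1$ and $n_K=2$ for $K\geq3$. From $Q+|\nabla Q|\lesssim(1+|y|)^{-1/2}e^{-|y|}$ we get $Q(y)Q(y-Z)\lesssim G$ for $|Z|\ge z$, and hence
\be\label{inter}
\lam^2\Big(f\big(\textstyle\sum q_k\big)-\sum f(q_k)\Big)=O(G).
\ee
Let $I=Q^3*Q$, seen as a function of the radius. Then there is $c_*>0$ with
\be\label{conv}
I(z)=(c_*+o(1))G,\qquad(Q*Q)(z)=\Big(\frac{c_*}2+o(1)\Big)zG .
\ee
Indeed $I=(1-\Delta)^{-1}(Q^3*Q^3)$ and $Q*Q=(1-\Delta)^{-2}(Q^3*Q^3)$. The kernels of these operators are $K_0(r)/2\pi$ and $rK_1(r)/4\pi$, and both Bessel functions are equivalent to $(\pi/2r)^{1/2}e^{-r}$. Since $Q^3*Q^3\lesssim e^{-2|y|}$, \eqref{conv} follows by dominated convergence.

A cruder bound is enough elsewhere. A product of functions $T_kY$, $Y\in\mathcal Y$, in which two different indices occur is $O(G^{1-\eta})$ after rescaling, in $L^1$ and in every Sobolev norm. The same holds for all its derivatives $\pa_j$, because $\pa_jT_kY$ is again of the form $T_k\tilde Y$, with $\tilde Y\in\mathcal Y$ polynomial in $(b,\beta)$.

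To keep track of derivatives, we write $F\in\OO_n$ when $F$ is a smooth function of $p$ and, for every $\eta>0$,
$$|F|+\sum_{j=1}^3|\pa_jF|+\varpi\sum_{j=4}^6|\pa_jF|\lesssim\varpi^n,\qquad\varpi=\nu+G^{\frac12-\eta}.$$
Thus $b,\beta\in\OO_1$, the products above belong to $\OO_2$, and $\OO_n\OO_{n'}\subset\OO_{n+n'}$.

\subsection{The reduced vector field}

Let
$$W(z)=\frac12\sum_{k=1}^{K-1}\cos(k\theta)I(z_k),\qquad a=\frac{2n_Kc_*\cos\theta}{M_2},\qquad V^0=(-b,2\beta,0,0)\in\RR^6 .$$
By \eqref{conv}, $W=(aM_2/4+o(1))G$. If $\cos\theta=0$, then $4$ divides $K$ and the leading terms of $W$ are those with $k=\pm2$. For these, $\cos2\theta=-1$ and $z_2=2\cos(\pi/K)z<2z$. Hence for some $\eta_0>0$,
\be\label{repulsive}
W\le-G^{2-\eta_0}\qquad\text{whenever }\cos\theta\le0 .
\ee

\begin{proposition}[Approximate solution]\label{propP}
\

\noindent{\em 1. Vector field}: There is a unique $V=V(p)\in\RR^6$ such that $\Psi:=i\sum_{j=1}^6V_j\pa_jP-S'(P)$ satisfies
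\be\label{psiorth}
\la\Psi,\pa_jP\ra=0,\qquad0\le j\le6 .
\ee
We have $V-V^0\in\OO_2$, $\Psi\in\OO_2$ and
\be\label{Vlaw}
|V-V^0|\lesssim\nu^2+zG,\qquad V_4=-a\,zG+O(\nu^2)+o(zG).
\ee
{\em 2. Null space}: For $0\le j\le6$,
\be\label{nullP}
\LL\pa_jP-\mathcal R_j\in\{0,\,2P,\,-Z_1,\,2Z_2,\,2Z_3\},\qquad\mathcal R_j=O(\nu+G^{1-\eta}),\quad\mathcal R_j\in\OO_1 .
\ee
{\em 3. Invariants}: With a remainder which belongs to $\OO_3$,
\be\label{EP}
\frac{\lam^2E(P)}K=\frac{M_0}2|\beta|^2+\frac{M_2}8b^2-W(z)+O(\nu G^{1-\eta}+G^{2-\eta}).
\ee
Moreover
\be\label{DP}
\frac{D(P)}K-M_0\frac{X\cdot\beta}\lam+\frac{M_2}2b\in\OO_2,\qquad\frac{J(P)}K-M_0\frac{X^\perp\cdot\beta}\lam\in\OO_2 .
\ee
\end{proposition}

\pf{Proposition \ref{propP}}

\step1{Normalization and single bubbles.}

Setting $b=\beta=0$ changes $\la q_k,q_l\ra$ by $O(\nu G^{1-\eta})$. Therefore $c-1\in\OO_2$, and \eqref{conv} gives
\be\label{claw}
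c^2-1=-\frac{n_Kc_*\cos\theta}{2M_0}zG+O(\nu^2)+o(zG).
\ee
A direct computation gives, for $Y\in\mathcal Y$,
\begin{align*}
\pa_jq_k&=T_kY_j+O(\nu),\\
(1-\lam^2\Delta)T_kY&=T_k\big((1-\Delta)Y+ib\Lambda Y-2i\beta\cdot\nabla Y\big)+O(\nu^2),\\
V^0\cdot\pa\,T_kY&=T_k(b\Lambda Y-2\beta\cdot\nabla Y)+O(\nu^2).
\end{align*}
The remainders are images under $T_k$ of polynomials in $(b,\beta)$ with coefficients in $\mathcal Y$. Since $\lam^2(f'(P)-f'(q_k))T_kY=O(G^{1-\eta})$, we get
\be\label{frame}
(iV^0\cdot\pa-\LL)T_kY=-T_kLY+O(\nu^2+G^{1-\eta}).
\ee
We also have $\pa_jP=\sum_kT_kY_j+O(\nu+G^{1-\eta})$. Then \eqref{nullP} follows from \eqref{null}.

\step2{The vector field.}

Let $\Psi^0=iV^0\cdot\pa P-S'(P)$. We have $iV^0\cdot\pa q_k-S'(q_k)=O(\nu^2)$ and
$$S'(P)=c\sum S'(q_k)-(c^3-c)\sum T_kQ^3-c^3\lam^2\Big(f\big(\textstyle\sum q_k\big)-\sum f(q_k)\Big).$$
By \eqref{inter},
$$\Psi^0=(c^3-c)\sum T_kQ^3+O(\nu^2+G),\qquad\Psi^0\in\OO_2 .$$
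The conditions \eqref{psiorth} with $j\geq1$ form a linear system for $V-V^0$. Its matrix is $\la i\pa_jP,\pa_lP\ra=K\la iY_j,Y_l\ra+O(\nu+G^{1-\eta})$, which is invertible. This defines $V$ and gives the first bound in \eqref{Vlaw}, as well as $V-V^0,\Psi\in\OO_2$.

Since $\la Q^3,Y_1\ra=-M_0$, the condition with $j=1$ reads
$$\frac{M_2}4V_4=M_0(c^3-c)+O(\nu^2)+o(zG).$$
With \eqref{claw}, this is the law for $V_4$. The condition with $j=0$ holds automatically, because $M(P)$ is constant and $S$ is invariant under phase shifts.

\step3{The invariants.}

We have $\lam^2E(q_k)=\frac{M_0}2|\beta|^2+\frac{M_2}8b^2$. The function $\lam^2E(P)-\sum\lam^2E(q_k)$ is $O(G^{1-\eta})$ together with all its derivatives. Setting $b=\beta=0$ changes it by a term which is $O(\nu G^{1-\eta})$ and lies in $\OO_3$. We may thus assume $b=\beta=0$.

Then $S'(q_k)=0$, so that $S'(\sum q_k)=O(G)$ and $S(P)=S(\sum q_k)+O(G^{2-\eta})$. In the expansion of $|\sum q_k|^4$, a monomial in which no index occurs three times or more splits into two pairs of distinct indices. Its contribution is $O(G^{2-\eta})$. Hence
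\begin{align*}
S(P)&=\frac{KM_0}2+\sum_{k\ne l}\Big(\frac12\la(1-\lam^2\Delta)q_k,q_l\ra-\lam^2\la f(q_k),q_l\ra\Big)+O(G^{2-\eta})\\
&=\frac{KM_0}2-KW+O(G^{2-\eta}),
\end{align*}
and the remainder may be differentiated. This proves \eqref{EP}. The main terms in \eqref{DP} are $D(q_0)$ and $J(q_0)$. All other terms contain $c^2-1$ or two different bubbles. This ends the proof of Proposition \ref{propP}.

\medskip
We next localize \eqref{coer0}. Take a partition of unity $\chi_*^2+\sum\chi_k^2=1$, where $\chi_k$ equals $1$ for $|x-R^kX|\le\lam z/8$ and $0$ for $|x-R^kX|\ge\lam z/4$. The localization errors, the tails of the bubbles and the phases contribute $(o(1)+O(\nu))\|w\|_\lam^2$. Hence for all $w\in H^1$, and $\varphi=Q$ or $\rho$,
\be\label{coer1}
\la\LL w,w\ra\ge c_0\|w\|_\lam^2-C\sum_k\ \sum_{Y\in\{Q,\,y_1Q,\,y_2Q,\,|y|^2Q,\,i\varphi\}}\la w,T_kY\ra^2 .
\ee
For equivariant $w$, the product $\la w,T_kY\ra$ does not depend on $k$, and \eqref{coer1} yields
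\be\label{coer}
\la\LL w,w\ra\ge c_0\|w\|_\lam^2-C\Big(\la w,P\ra^2+\sum_{j=0}^6\la w,Z_j\ra^2\Big).
\ee

\subsection{Decomposition of the flow}

Let $u$ be an equivariant solution of mass $KM_0$. Assume that on some time interval it stays close, in the norm $\|\cdot\|_\lam$, to functions $e^{i\gamma}\mathcal Q_{\lam,X}$ with $z$ large. We have $\la\pa_0P,Z_0\ra=KM_0$ and $\la\pa_0P,Z_l\ra=0$ for $l\ge1$. So the matrix $\la\pa_jP,Z_l\ra$, $0\le j,l\le6$, is block triangular and has a bounded inverse. The implicit function theorem then provides $\mathcal C^1$ parameters $\gamma(t),p(t)$ such that
\be\label{decomp}
u=e^{i\gamma}(P+\e),\qquad\la\e,Z_j\ra=0\quad(0\le j\le6),
\ee
and $N:=\nu+\|\e\|_\lam$ is small. For a necklace, $N\to0$ and $z\to+\infty$ as $t\to T$. Note that $\e$ is not rescaled. Since $M(u)=M(P)$,
\be\label{mass}
\la\e,P\ra=-\tfrac12\|\e\|_{L^2}^2 .
\ee

A dot denotes $\pa_s=\lam^2\pa_t$ at fixed $x$. Let
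$$m_0=\dot\gamma-1,\qquad(m_1,\dots,m_6)=\Big(\frac{\dot\lam}\lam,\frac{\dot X}\lam,\dot b,\dot\beta\Big)-V(p).$$
Then \eqref{nls} is equivalent to
\be\label{eqe}
i\dot\e=\LL\e-i\sum_{j=0}^6m_j\pa_jP-\Psi+m_0\e-\NN(\e),
\ee
where $\NN(\e)=\lam^2\big(f(P+\e)-f(P)-f'(P)\e\big)$.

\begin{lemma}[Energy bound and modulation equations]\label{lemmod}
We have
\begin{gather}
c_0N^2\le\lam^2E(u)+KW(z)+CG^{2-\eta},\label{energy}\\
|m_0|\lesssim\|\e\|_\lam+\nu^2+G^{1-\eta},\qquad|m_j|\lesssim(N+G^{1-\eta})\|\e\|_\lam\quad(j\ge1),\label{mod}\\
\Big|\frac{\dot\lam}\lam+b\Big|+\Big|\frac{\dot X}\lam-2\beta\Big|+|\dot\beta|\lesssim N^2+zG,\qquad\dot b=-a\,zG+O(N^2)+o(zG).\label{laws}
\end{gather}
If $u\in\Sigma$, then
\be\label{DJ}
D(u)=D(P)+D(\e),\qquad J(u)=J(P)+J(\e).
\ee
\end{lemma}

\pf{Lemma \ref{lemmod}}

By \eqref{decomp}, $\la S'(P),\e\ra=-\la\Psi,\e\ra$. Expanding $S(P+\e)$ gives
\be\label{expand}
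\lam^2E(u)=\lam^2E(P)-\la\Psi,\e\ra+\frac12\la\LL\e,\e\ra-\lam^2\la P,|\e|^2\e\ra-\frac{\lam^2}4\int|\e|^4 .
\ee
Then \eqref{energy} follows from \eqref{EP}, \eqref{coer}, \eqref{mass} and Young's inequality.

Differentiating the orthogonality conditions gives
\be\label{system}
m_0\la i(P+\e),Z_l\ra+\sum_{j=1}^6m_j\big(\la\pa_jP,Z_l\ra-\la\e,\pa_jZ_l\ra\big)=\Gamma_l,\qquad0\le l\le6,
\ee
with $\Gamma_l=\la\e,\LL(iZ_l)+V\cdot\pa Z_l\ra+\la i\Psi+i\NN(\e),Z_l\ra$. For $l\ge1$ the coefficient of $m_0$ reduces to $\la i\e,Z_l\ra$, and \eqref{psiorth}, \eqref{nullP}, \eqref{mass} give
\be\label{Gamma}
\Gamma_l=\delta_{l1}\|\e\|_{L^2}^2+\la\e,V\cdot\pa Z_l-\mathcal R_l\ra+\la i\NN(\e),Z_l\ra .
\ee
This proves \eqref{mod}, and \eqref{laws} follows with \eqref{Vlaw}.

The family of profiles $P$ is invariant under dilations and rotations. So $i\Lambda P$ and $ix^\perp\cdot\nabla P$ are linear combinations of $Z_1,\dots,Z_6$, and the cross terms in $D(P+\e)$ and $J(P+\e)$ vanish. This ends the proof of Lemma \ref{lemmod}.

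\section{Blow up speed and existence}\label{secspeed}

\subsection{The interaction regime}

Assume $\cos\theta>0$, and consider times at which $\lam^2E\le G$. By \eqref{energy}, $N\lesssim\sqrt G$. Let
$$\hat b=\frac b{\sqrt G}=O(1),\qquad b_*=\sqrt{2a},\qquad d\tau=z\sqrt G\,ds .$$
From \eqref{laws} we have $\dot z=bz+O(\sqrt G)$, $\dot b=-(a+o(1))zG$ and $|\dot\lam|+|\dot X|\lesssim\lam\sqrt G$. Also $\dot G=-(1+o(1))G\dot z$. Therefore, with $o(1)\to0$ as $z\to+\infty$,
\be\label{ode}
\begin{gathered}
\frac{dz}{d\tau}=\hat b+o(1),\qquad\frac{d\hat b}{d\tau}=\frac{\hat b^2-b_*^2}2+o(1),\\
\frac d{d\tau}\log\frac G{\lam^2}=-\hat b+o(1),\qquad\Big|\frac{dX}{d\tau}\Big|\lesssim\frac{|X|}{z^2}.
\end{gathered}
\ee

\begin{lemma}[Control of the interaction]\label{lemtrap}
Let $u$ be a necklace and let $t$ be close to $T$. If $E\le0$, then $\cos\theta>0$ and $\hat b>b_*/2$. If $E>0$, then $N+zG\lesssim\lam$.
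\end{lemma}

\pf{Lemma \ref{lemtrap}}

If $\cos\theta\le0$, then \eqref{repulsive} and \eqref{energy} give $N^2+G^{2-\eta_0}\lesssim\lam^2E$, which proves the lemma in this case. Let $\cos\theta>0$. We claim that for $t$ close to $T$,
\be\label{trap}
G\ge e^5\lam^2E\quad\text{implies}\quad\hat b>b_*/2 .
\ee
Suppose that this fails at some time, and follow the solution forward as long as $G\ge\lam^2E$. By \eqref{ode}, $d\hat b/d\tau\le-a/2$ whenever $|\hat b|\le b_*/2$. Hence $\hat b$ stays below $b_*/2$, and it stays below $-b_*/2$ once $\tau$ has increased by $2b_*/a$. During this first interval, $z$ increases and $\log(G/\lam^2)$ decreases by at most $2b_*^2/a=4$. Afterwards $z$ decreases and $G/\lam^2$ increases. So the condition $G\ge\lam^2E$ is never lost and $z$ is bounded. This contradicts \eqref{necklace} and proves \eqref{trap}.

The case $E\le0$ follows. If $E>0$, then by \eqref{trap} and \eqref{ode} the ratio $G/\lam^2$ decreases whenever it exceeds $e^5E$. It is therefore bounded, and \eqref{energy} ends the proof of Lemma \ref{lemtrap}.

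\begin{proposition}[Logarithmic speed]\label{propspeed}
Let $u$ be a necklace with $E\le0$. Then $E=0$, $T=+\infty$, $X(t)\to X_\infty\ne0$, and
\be\label{speed}
\lam=\frac{\kappa|X_\infty|+o(1)}{2\log t},\qquad s=t^{1+o(1)},\qquad N\lesssim\sqrt G=\frac{1+o(1)}{b_*s\log s}.
\ee
\end{proposition}

\pf{Proposition \ref{propspeed}}

The system \eqref{ode} holds for all $t$ close to $T$, with $b_*/2<\hat b\lesssim1$. Since $z\to+\infty$, we have $\tau\to+\infty$ and $s\to+\infty$. The equilibrium $b_*$ of the equation for $\hat b$ is repulsive: if $|\hat b-b_*|\ge\delta$ at a late enough time, then $\hat b$ leaves the above range. So $\hat b\to b_*$, and
$$\frac d{ds}\frac1{z\sqrt G}=\Big(\frac12+o(1)\Big)\frac{dz}{d\tau}\to\frac{b_*}2 .$$
This gives $z=(2+o(1))\log s$ and the law for $G$. As $\int d\tau/z^2<\infty$, $X$ has a non zero limit. The laws for $\lam=\kappa|X|/z$ and $t=\int\lam^2ds$ follow. Finally $\lam^2|E|\lesssim G$ by \eqref{energy}, which forces $E=0$.

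\subsection{Existence}

For a bounded Lipschitz function $\psi$, the local conservation of mass gives
\be\label{tail}
\Big|\,\|\psi u(t_2)\|_{L^2}-\|\psi u(t_1)\|_{L^2}\Big|\le2\int_{t_1}^{t_2}\|\nabla\psi\cdot\nabla u\|_{L^2}\,dt .
\ee
We use this with $\psi=\min((|x|-\varrho)_+,n)$ and let $n\to\infty$. Since $\kappa\le2$, for $\varrho\geq4|X|$ we have
\be\label{tailP}
\lam\|\nabla u\|_{L^2(|x|>\varrho)}\lesssim\|\e\|_\lam+G .
\ee
For a necklace with $\limsup|X|<\varrho$ we have $\|\psi u(t_2)\|_{L^2}\to0$ as $t_2\to T$, for each $n$. Hence
\be\label{tail2}
\|(|x|-\varrho)_+u(t)\|_{L^2}\le2\int_t^T\|\nabla u\|_{L^2(|x|>\varrho)}\,dt' .
\ee

\begin{proposition}[Existence]\label{propexist}
If $\cos\theta>0$, there is a necklace with $E=0$.
\end{proposition}

\pf{Proposition \ref{propexist}}

\step1{Uniform backward bounds.}

Take $z=n$ and $\beta=0$. For large $n$, by \eqref{EP}, there is $b$ with $\hat b\in(b_*/2,2b_*)$ and $E(P)=0$. Let $u_n$ be the backward solution with data $P$, and fix a large $z_*$.

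As long as $z\ge z_*$, the bound $N\lesssim\sqrt G$ shows that the decomposition \eqref{decomp} persists. By \eqref{ode}, the interval $[b_*/2,2b_*]$ is backward invariant for $\hat b$. So $dz/d\tau$ is comparable to $1$, and $z$ reaches $z_*$ in finite backward time.

Using \eqref{group}, we arrange that this happens at $t=0$ with $|X|=1$. The data are then taken at some time $t_n>0$. On $[0,t_n]$, \eqref{ode} gives $\frac12\le|X|\le2$, and $dz/dt$ is comparable to $z^3\sqrt G$. Thus $t_n\to+\infty$, and $z(t)$ lies between two functions which are independent of $n$ and tend to infinity. In particular $u_n$ is bounded in $H^1$ on compact time intervals. Moreover
$$\int_0^{t_n}\frac{\sqrt G}\lam\,dt\lesssim\int_{z_*}^\infty\frac{dz}{z^2},$$
so \eqref{tail} and \eqref{tailP} with $\varrho=8$ show that $u_n(0)$ is bounded in $\Sigma$.

\step2{The limit.}

A subsequence of $u_n(0)$ converges in $H^{1/2}$. By continuity of the flow, there is an equivariant solution $U$ on $[0,+\infty)$ such that, for every $t$, $u_n(t)\to U(t)$ strongly in $H^{1/2}\subset L^4$ and weakly in $H^1$. Hence $E(U)\le0$. For each $t$ we extract a limit of the parameters and pass to the weak limit in $N\lesssim\sqrt G$. This shows that $U$ is a necklace, and $E(U)=0$ by Proposition \ref{propspeed}.

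\subsection{Reduction of collisions to zero energy}

The function $\mathcal Cu(-1/t)$ is a rescaling of $e^{-i|x|^2/4t}u(t)$. Let $u\in\Sigma$ be a necklace such that
\be\label{chirp}
\frac{\lam(t)\|xu(t)\|_{L^2}}{|t|}\to0\qquad\text{as }t\to T.
\ee
Then $e^{-i|x|^2/4t}u(t)$ also satisfies \eqref{necklace}, with another phase $\gamma$. Indeed $|X|+\lam+\|x\e\|_{L^2}\lesssim\|xu\|_{L^2}$. On each bubble, the factor $e^{-i|x|^2/4t}$ therefore changes $b$ and $\beta$ by $o(1)$, and it changes $\|\e\|_\lam$ by $O(\lam\|x\e\|_{L^2}/|t|)=o(1)$.

\begin{proposition}[Collisions]\label{propcoll}
Let $u$ be a necklace with $T=0$. Then $E>0$ and $X(t)$ has a limit $X_0$. If $X_0=0$, then $u\in\Sigma$, $\Var(u(t))=8Et^2$, and $\mathcal Cu$ is a necklace of zero energy.
\end{proposition}

\pf{Proposition \ref{propcoll}}

Proposition \ref{propspeed} gives $E>0$, and $\lam\to0$ because $u$ blows up. By Lemma \ref{lemtrap} and \eqref{laws},
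$$\nu\lesssim\lam,\qquad\|\nabla\e\|_{L^2}\lesssim1,\qquad|X_t|\lesssim1 .$$
So $X$ converges. Assume $X_0=0$. For each $\varrho>0$, the norm $\|\nabla u\|_{L^2(|x|>\varrho)}$ stays bounded. By \eqref{tail2}, $u\in\Sigma$ and $\limsup\|xu\|_{L^2}\le\varrho\|u\|_{L^2}$. Hence $\Var(u)\to0$ and $\|x\e\|_{L^2}\to0$.

It follows that $|D(\e)|\le\|x\e\|_{L^2}\|\nabla\e\|_{L^2}\to0$. Also $D(P)\to0$ by \eqref{DP}. Now \eqref{DJ} and \eqref{virial} give $D=4Et$ and $\Var=8Et^2$, so that
$$E\big(e^{-i|x|^2/4t}u(t)\big)=E-\frac D{2t}+\frac{\Var}{8t^2}=0 .$$
Since \eqref{chirp} holds, $\mathcal Cu$ is a necklace. This ends the proof of Proposition \ref{propcoll}.

\section{Uniqueness}\label{secuniq}

In this section $u$ is a zero energy necklace, normalized by a scaling and a rotation so that $X_\infty=(2/\kappa,0)$. By \eqref{speed}, powers of $\lam$, $z$ and $s/t$ can be absorbed into $t^\eta$.

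\subsection{Backward energy estimate}

Let $|v|_\lam=\lam^{1/2}\|v\|_{L^4}+\lam^{3/2}\|\nabla v\|_{L^4}$. Multiplication by a function of $W^{1,4}(\RR^2)$ is bounded on $H^1$, and $H^1\subset L^8$. Hence for $\|v\|_\lam,\|\tilde v\|_\lam\le1$,
\be\label{nonlin}
\begin{gathered}
\|\NN(v)\|_\lam\lesssim|v|_\lam\|v\|_\lam,\\
\|\NN(v)-\NN(\tilde v)\|_\lam\lesssim(|v|_\lam+|\tilde v|_\lam)(1+|v|_\lam+|\tilde v|_\lam)\|v-\tilde v\|_\lam .
\end{gathered}
\ee
On an $s$-interval $\mathcal I$ of length at most one, $\lam$ is almost constant. We rescale, view \eqref{eqe} as a forced free Schr\"odinger equation, and apply the Strichartz estimate in $L^4W^{1,4}$. This norm is finite by the Cauchy theory, and the term $\NN(\e)$ is absorbed thanks to the first line of \eqref{nonlin}. We obtain
\be\label{strich}
\Big(\int_{\mathcal I}|\e|_\lam^4\,ds\Big)^{1/4}\lesssim\sup_{\mathcal I}\big(\|\e\|_\lam+|m|+\|\Psi\|_\lam\big).
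\ee
This bound uses only \eqref{eqe} and the smallness of $\e$, not the orthogonality conditions.

\begin{lemma}[Linear estimate]\label{lemlin}
Let $\omega,C_1>0$, and let $h\geq0$ satisfy $\int_s^{s+1}h=o(1/s)$. There exist $s_0$ and $C_2$ such that the following holds for all $s_1\ge s_0$, $B\ge0$ and $\iota\in\{0,1\}$. Let $w\in\mathcal C([s_1,+\infty),H^1)$ be an equivariant solution of
\be\label{eqw}
i\dot w=\LL w-i\sum_{j=0}^6n_j\pa_jP-\iota\Psi+F
\ee
with $\|w\|_\lam=O(1/s)$. Assume that for $s\ge s_1$,
\begin{gather*}
\|F\|_\lam\le h(\|w\|_\lam+Bs^{-\omega})+Bs^{-\omega-1},\qquad\iota(\|\Psi\|_\lam+s\|\dot\Psi\|_\lam)\le Bs^{-\omega},\\
|\la w,P\ra|+\sum_j|\la w,Z_j\ra|\le C_1\sqrt G\|w\|_\lam+Bs^{-\omega-1},\qquad|n|\le C_1\|w\|_\lam+Bs^{-\omega}.
\end{gather*}
Then $\|w\|_\lam\le C_2Bs^{-\omega}$ for all $s\ge s_1$.
\end{lemma}

\pf{Lemma \ref{lemlin}}

Let
$$H=\tfrac12\la\LL w,w\ra-\iota\la\Psi,w\ra,\qquad\mathcal H=H+CB^2s^{-2\omega}.$$
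By \eqref{coer}, for $C$ large, $\mathcal H$ is comparable to $\|w\|_\lam^2+B^2s^{-2\omega}$. Since $i\pa_tw+\Delta w\in L^1_{loc}H^1$, the function $H$ is absolutely continuous. Using \eqref{eqw} and \eqref{psiorth},
$$\dot H=\tfrac12\la\dot\LL w,w\ra-\iota\la\dot\Psi,w\ra-\sum_jn_j\la w,\LL\pa_jP\ra-\la\LL w-\iota\Psi,iF\ra .$$
By \eqref{laws}, $|\la\dot\LL w,w\ra|\lesssim\sqrt G\|w\|_\lam^2$. By \eqref{nullP}, $|\la w,\LL\pa_jP\ra|\lesssim\sqrt G\|w\|_\lam+Bs^{-\omega-1}$. With $\delta=\frac12\min(\omega,1)$, we get
$$|\dot{\mathcal H}|\le C(h+\sqrt G)\mathcal H+CBs^{-\omega-1}\mathcal H^{1/2}\le\Big(C(h+\sqrt G)+\frac\delta s\Big)\mathcal H+CB^2s^{-2\omega-1}.$$
Now $\sqrt G=o(1/s)$ by \eqref{speed}. Gronwall's lemma gives, for $s'\ge s\ge s_1$,
$$\mathcal H(s)\lesssim(s'/s)^{2\delta}\mathcal H(s')+B^2s^{-2\omega}.$$
The first term tends to zero as $s'\to+\infty$. This proves Lemma \ref{lemlin}.

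\begin{proposition}[Improved bounds]\label{propimp}
We have
\be\label{improved}
\|\e\|_{H^1}+|m|\lesssim t^{-2+\eta},\qquad\|x\e\|_{L^2}\lesssim t^{-1+\eta}.
\ee
Moreover $u\in\Sigma$, $D(u)=J(u)=0$ and $\Var(u)=KM_0|X_\infty|^2$.
\end{proposition}

\pf{Proposition \ref{propimp}}

We apply Lemma \ref{lemlin} to \eqref{eqe}, with $\iota=1$, $n=m$, $F=m_0\e-\NN(\e)$ and $\omega=2-\eta$. By \eqref{nonlin}, \eqref{strich} and \eqref{speed}, we may take $h=C(\sqrt G+|\e|_\lam)$. Since $\Psi\in\OO_2$, \eqref{laws} gives $\|\Psi\|_\lam+s\|\dot\Psi\|_\lam\lesssim s^{-2+\eta}$. The other assumptions follow from \eqref{decomp}, \eqref{mass} and \eqref{mod}. This proves the first bound in \eqref{improved}.

The second bound follows from \eqref{tailP} and \eqref{tail2} with $\varrho=5|X_\infty|$. The quantities $D(u)$ and $J(u)$ are constant, and they tend to zero by \eqref{DP} and \eqref{DJ}. Then $\Var(u)$ is constant too, and we evaluate it at $t=+\infty$.

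\subsection{The reduced equations}

Let $\tilde u$ be a second zero energy necklace with the same $X_\infty$. We put a tilde on the quantities attached to it, and compare the two solutions at the same time $t$. Let
\begin{gather*}
w=\e-\tilde\e,\qquad\delta(t)=|\lam-\tilde\lam|+|X-\tilde X|+t|b-\tilde b|+t|\beta-\tilde\beta|,\\
d(t)=\delta(t)+t\|w\|_{H^1}.
\end{gather*}
We say that a function $F$ of $(p,\e)$ is \emph{of order $n$}, and write $F=[n]$, if
$$|F|+|\tilde F|\lesssim t^{-n+\eta}\qquad\text{and}\qquad|F-\tilde F|\lesssim t^{-n+\eta}d(t).$$
Orders add under multiplication. We shall use three facts.
\begin{itemize}
\item[(a)] Every $F\in\OO_n$ is of order $n$, with $\delta$ in place of $d$. Indeed, on the segment joining $p$ to $\tilde p$ we have $z=(2+o(1))\log t$ and $\nu\lesssim t^{-1+\eta}$.
\item[(b)] $\e$ is of order $1$. By \eqref{improved}, the terms of degree at least two in $\e$ in \eqref{expand} and \eqref{Gamma} are of order $3$.
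\item[(c)] $D(\e)$ and $J(\e)$ are of order $2$. Indeed, an integration by parts bounds $D(\e)-D(\tilde\e)$ and $J(\e)-J(\tilde\e)$ by $C\big(\|(1+|x|)\e\|_{L^2}+\|(1+|x|)\tilde\e\|_{L^2}\big)\|w\|_{H^1}$.
\end{itemize}

Let $\mu=M_2/M_0$ and $\zeta=z/\kappa$. Write $X=|X|e_\alpha$, with $e_\alpha=(\cos\alpha,\sin\alpha)$ and $\alpha(t)\to0$. Define
\begin{gather*}
r=(|X|^2+\mu\lam^2)^{1/2},\qquad b_0(z)=\Big(\frac{8W(z)}{M_2(1+\mu\zeta^{-2})}\Big)^{1/2},\\
\Phi(z)=\frac{\kappa(\zeta^2+\mu)^2}\zeta b_0(z),\qquad\sigma=\int_{z_*}^z\frac{dz'}{\Phi(z')}.
\end{gather*}
Between $z$ and $\tilde z$, the functions $b_0$ and $\Phi$ are equal to $t^{-1+o(1)}$, and their derivatives are $O(t^{-1+\eta})$.

\begin{lemma}[First order system]\label{lemred}
We have
\begin{gather}
b=b_0(z)+[2],\qquad\beta=\frac{\mu b_0(z)}{2\zeta}e_\alpha+[2],\label{slave}\\
r_t=[2],\qquad\alpha_t=[2],\qquad\sigma_t=r^{-2}+[1].\label{reduced}
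\end{gather}
\end{lemma}

\pf{Lemma \ref{lemred}}

\step1{Conservation laws.}

Since $D(u)=J(u)=0$, \eqref{DP}, \eqref{DJ} and (c) give $\beta=\frac{\mu b}{2\zeta}e_\alpha+[2]$. Since $E(u)=0$, \eqref{expand} and (b) give $\lam^2E(P)=[3]$. Inserting both into \eqref{EP}, we find $b^2-b_0^2=[3]$. Now $b>0$ by Lemma \ref{lemtrap}, so $(b+b_0)^{-1}$ is of order $-1$. This proves \eqref{slave}.

\step2{Modulation equations.}

The matrix of the system \eqref{system} and its inverse are of order $0$, and the right hand side is of order $1$. So $m_0=[1]$. For $l\geq1$, both $m_0\la i\e,Z_l\ra$ and, by \eqref{Gamma}, $\Gamma_l$ are of order $2$. The last six equations of \eqref{system} then give $m_j=[2]$ for $j\ge1$. As $V-V^0\in\OO_2$,
$$\lam_t=-\frac{b_0}\lam+[2],\qquad X_t=\frac{\mu b_0}{|X|}e_\alpha+[2].$$
The laws for $r$ and $\alpha$ follow. Using $\lam^2=r^2/(\zeta^2+\mu)$, we also get $z_t=r^{-2}\Phi(z)+[2]$. Dividing by $\Phi$ ends the proof of Lemma \ref{lemred}.

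\subsection{Contraction and proof of Theorem \ref{thmain}}

The parameters $\lam$ and $X$ are Lipschitz functions of $(r,\alpha,z)$, and $|z-\tilde z|\lesssim t^{-1+\eta}|\sigma-\tilde\sigma|$. With \eqref{slave}, this gives
\be\label{delta}
\delta\lesssim t^\eta\big(|r-\tilde r|+|\alpha-\tilde\alpha|\big)+t^{-1+\eta}|\sigma-\tilde\sigma|+t^{-1+\eta}\min(1,d).
\ee
The two solutions have the same limits $r_\infty$ and $\alpha_\infty=0$. Integrating \eqref{reduced} gives $|r-\tilde r|+|\alpha-\tilde\alpha|\lesssim t^{-1+\eta}$ and $|\sigma-\tilde\sigma|\lesssim t^\eta$. Hence $\delta\lesssim t^{-1+\eta}$, and
$$\Delta_1:=\sup_{t\ge t_1}t^{1/2}\delta(t)$$
is finite. In what follows $t_1$ is large and the constants do not depend on it.

\begin{lemma}[Control of the remainders]\label{lemw}
For $t\ge t_1$, we have $d(t)\lesssim t^{-1/2+\eta}\Delta_1$.
\end{lemma}

We postpone the proof of this lemma and first derive the theorem.

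\pf{Theorem \ref{thmain}}

\step1{Uniqueness at zero energy.}

Subtract the equations \eqref{reduced} for the two solutions and integrate the first two from infinity. By Lemma \ref{lemw}, for $t\ge t_1$,
\be\label{diff}
|r-\tilde r|+|\alpha-\tilde\alpha|+|(\sigma-\tilde\sigma)_t|\lesssim t^{-3/2+\eta}\Delta_1 .
\ee
In particular $\sigma-\tilde\sigma$ has a finite limit. Replacing $\tilde u$ by $\tilde u(\cdot+t_*)$ preserves $X_\infty$ and, by \eqref{reduced}, subtracts $t_*/r_\infty^2$ from this limit. We choose $t_*$ so that the limit is zero, and apply \eqref{diff} to the new pair of solutions.

Then $|\sigma-\tilde\sigma|\lesssim t^{-1/2+\eta}\Delta_1$, and \eqref{delta} gives $\delta\lesssim t^{-3/2+\eta}\Delta_1$. Thus
$$\Delta_1\lesssim t_1^{-1+\eta}\Delta_1,$$
and $\Delta_1=0$ for large $t_1$. By Lemma \ref{lemw}, $(p,\e)=(\tilde p,\tilde\e)$ for $t\ge t_1$. Then $m_0=\tilde m_0$ by \eqref{system}, and $\gamma-\tilde\gamma$ is constant.

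Part 1 now follows from Lemma \ref{lemtrap} and Propositions \ref{propspeed}, \ref{propexist} and \ref{propimp}. The convergence \eqref{Ulaw} holds in $H^1$ because $(N+zG)/\lam\to0$.

\step2{Parts 2 and 3.}

If $T=0$ and $X_0=0$, then $v=\mathcal Cu$ is a zero energy necklace by Proposition \ref{propcoll}, and part 1 applies to it.

Conversely, let $v\in\Sigma$ be a global necklace with $\lam\to0$ and $X=o(t)$. By \eqref{virial}, $\|xv(t)\|_{L^2}\lesssim t$, so \eqref{chirp} holds. Hence $\mathcal Cv$ is a necklace with $T=0$ and $X_0=0$. This proves the converse in part 2. It also proves part 3, since $v=\mathcal C\mathcal Cv$ has zero energy by Proposition \ref{propcoll}.

Finally, let $u=\mathcal Cv$ be a collision and let $X_\infty$ be attached to $v$. Then $8E(u)=\Var(v)=KM_0|X_\infty|^2$. By \eqref{speed}, the scale of $u$ is
$$\lam=\frac{(\kappa|X_\infty|+o(1))|t|}{2|\log|t||}.$$
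As $\lam^2\|\nabla u\|_{L^2}^2\to KM_0$, we obtain \eqref{rate}. The proof of Theorem \ref{thmain} is complete.

\pf{Lemma \ref{lemw}}

We use the rescaled time of $u$, and let $\vartheta=\lam^2/\tilde\lam^2\to1$. Subtract from \eqref{eqe} the equation of $\tilde\e$ multiplied by $\vartheta$. Then $w$ solves \eqref{eqw} with $\iota=0$, $n=m-\tilde m$ and
\begin{align*}
F={}&(\LL-\vartheta\tilde\LL)\tilde\e-i\sum_j\tilde m_j(\pa_jP-\vartheta\,\pa_j\tilde P)-(\Psi-\vartheta\tilde\Psi)\\
&+(m_0\e-\vartheta\tilde m_0\tilde\e)-\big(\NN(\e)-\vartheta\tilde\NN(\tilde\e)\big).
\end{align*}

We first compare the two systems \eqref{system}, changing $\e$ at fixed $p$ and then $p$ at fixed $\e$. Using \eqref{improved} and $\Psi\in\OO_2$, we get
$$|n|\lesssim\|w\|_\lam+t^{-2+\eta}\delta .$$
Next, the Laplacians cancel in $\LL-\vartheta\tilde\LL=1-\vartheta-\lam^2(f'(P)-f'(\tilde P))$, so no derivative is lost. By (a), \eqref{nonlin} and \eqref{improved},
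$$\|F\|_\lam\lesssim h\big(\|w\|_\lam+t^{-2+\eta}\delta\big)+t^{-2+\eta}\delta,$$
where
$$h=t^{-2+\eta}+(|\e|_\lam+|\tilde\e|_\lam)(1+|\e|_\lam+|\tilde\e|_\lam).$$
By \eqref{strich}, $\int_s^{s+1}h\lesssim s^{-2+\eta}$. Finally $\la w,Z_j\ra=\la\tilde\e,\tilde Z_j-Z_j\ra$, and by \eqref{mass},
$$\la w,P\ra=\la\tilde\e,\tilde P-P\ra-\tfrac12\la w,\e+\tilde\e\ra .$$
All these products are $O(t^{-2+\eta}(\delta+\|w\|_\lam))$.

For $t\ge t_1$ we have $t^{-2+\eta}\delta\le t^{-5/2+\eta}\Delta_1$. So Lemma \ref{lemlin} applies with $\omega=\frac32-\eta$ and $B=C\Delta_1$. It gives $\|w\|_{H^1}\lesssim t^{-3/2+\eta}\Delta_1$, which proves Lemma \ref{lemw}.

\section{Symmetry breaking}\label{secbreak}

Let $\theta=0$. Throughout this section $\gamma$, $p$, $\e$ and $s$ are those of $U$. We set $\phi=P+\e=e^{-i\gamma}U$ and
$$g=\Big(\frac{2I(z)}{\la\rho,Q\ra}\Big)^{1/4}=s^{-\frac12+o(1)},\qquad\text{so that}\qquad\frac{|\dot g|}g\lesssim g^{2-\eta}.$$
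Let $u=e^{i\gamma}(\phi+w)$ be another solution, with no symmetry, such that
\be\label{boot}
\|w\|_\lam\le s^{-8}\quad\text{on }[s_0,s_1],
\ee
where $s_0$ is large. All constants below are independent of $s_0$, $s_1$ and $w$.

The function $\e+w$ also solves \eqref{eqe}. By \eqref{nonlin}, \eqref{strich} and \eqref{improved},
\be\label{eqwb}
i\dot w=\LL w+O(h\|w\|_\lam),\qquad\int_{[s,s+1]\cap[s_0,s_1]}h\lesssim g^{4-\eta}.
\ee
In the sequel, $h$ denotes any function with this last property.

\subsection{Modulation equations and mass transfer}

We decompose
$$w=\sum_{j=0}^7\sum_k\alpha_{j,k}T_kY_j+w^\perp,\qquad\la w^\perp,iT_kY_j\ra=0\quad\text{for all }j,k,$$
and view each $\alpha_j$ as a vector of $\RR^K$. By \eqref{coer1} with $\varphi=\rho$, the quantity $H=\la\LL w^\perp,w^\perp\ra$ is comparable to $\|w^\perp\|_\lam^2$.

The limiting polygon has vertices $x_k=R^kX_\infty$ and side $2$. Let $\chi_k$ be a fixed smooth cut off function, equal to $1$ for $|x-x_k|\le0.99$ and to $0$ for $|x-x_k|\ge1$. We measure the excess of mass of each bubble by
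$$\ell_k=\frac1{2\la\rho,Q\ra}\int\chi_k\big(|u|^2-|U|^2\big).$$
Let $(\mathcal Dv)_k=\sum_l(v_k-v_l)$, where $l$ runs over the nearest neighbors of $k$. The matrix $\mathcal D$ is symmetric and nonnegative, and its kernel consists of the constant vectors.

\begin{lemma}[Equations for the perturbation]\label{lembreak}
We have
\begin{gather}
|\dot\alpha_0+2\alpha_1|+|\dot\alpha_1+\alpha_4|+|\dot\alpha_4-\alpha_7|+\sum_{j=2,3}\big(|\dot\alpha_j-2\alpha_{j+3}|+|\dot\alpha_{j+3}|\big)\lesssim h\|w\|_\lam,\label{chain}\\
|\dot H|\lesssim g^2H+h\|w\|_\lam H^{1/2},\label{Hperp}\\
|\ell-\alpha_7|\lesssim g^{3.8}|\alpha|+g^{1.9}H^{1/2}+\|w\|_\lam^2,\label{ell}\\
\Big|\dot\ell-\frac{g^4}2\mathcal D\alpha_0\Big|\lesssim g^5|\alpha_0|+g^{3.8}\sum_{j\ge1}|\alpha_j|+g^{1.9}H^{1/2}+\|w\|_\lam^2 .\label{flux}
\end{gather}
\end{lemma}

\pf{Lemma \ref{lembreak}}

\step1{The coordinates.}

By \eqref{frame} and \eqref{laws}, $(i\pa_s-\LL)T_kY_j=-T_kLY_j+O(g^{4-\eta})$. By \eqref{null}, $LY_j$ is a real linear combination of the $iY_l$. Differentiating the orthogonality conditions therefore gives
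$$\la i\dot w^\perp-\LL w^\perp,T_kY_j\ra=\la w^\perp,(i\pa_s-\LL)T_kY_j\ra=O(g^{4-\eta}\|w\|_\lam).$$
We insert the decomposition into \eqref{eqwb} and take the scalar product with each $T_kY_j$. Using \eqref{null}, we obtain \eqref{chain} and $|\dot\alpha_7|\lesssim h\|w\|_\lam$. In turn $i\dot w^\perp=\LL w^\perp+O(h\|w\|_\lam)$, and \eqref{Hperp} follows as in the proof of Lemma \ref{lemlin}.

\step2{The local mass.}

Since $z=(2+o(1))/\lam$, we have $e^{-0.98/\lam}=g^{1.96+o(1)}$. So for $Y\in\mathcal Y$, the function $T_kY$ is $O(g^{1.9})$ in $H^1\cap L^\infty$ outside the disk $|x-x_k|\le0.99$. Also $\phi=\sum q_k+O(g^{4-\eta})$. Hence
$$\la T_lY_j,\chi_k\phi\ra=\delta_{kl}\la Y_j,Q\ra+O(g^{3.8}),\qquad\la w^\perp,\chi_k\phi\ra=\la w^\perp,\chi_k\phi-q_k\ra=O(g^{1.9}H^{1/2}).$$
As $\la Y_j,Q\ra=0$ for $j\le6$, this proves \eqref{ell}.

\step3{The flux.}

The local conservation of mass gives
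$$\la\rho,Q\ra\dot\ell_k=\lam^2\int\nabla\chi_k\cdot\Im\big(\bar\phi\nabla w+\bar w\nabla\phi+\bar w\nabla w\big).$$
On the support of $\nabla\chi_k$, the function $\phi$ and all the $T_lY_j$ are $O(g^{1.9})$. So every term is bounded by the right hand side of \eqref{flux}, except the one which is linear in $\alpha_0$.

To compute this term, let $Q_l=\lam^{-1}Q((x-R^lX)/\lam)$. On the same support, $q_l-Q_l$ and $\phi-\sum Q_n$ are $O(g^{3.9})$. Up to $O(g^5|\alpha_0|)$, the term is therefore
$$\lam^2\sum_{l\ne n}\alpha_{0,l}\int\nabla\chi_k\cdot(Q_n\nabla Q_l-Q_l\nabla Q_n)=\lam^2\sum_{l\neq n}\alpha_{0,l}\int\chi_k\big(Q_l^3Q_n-Q_n^3Q_l\big).$$
Here we integrated by parts and used $\Delta Q_l=\lam^{-2}Q_l-Q_l^3$. For $l\neq n$,
$$\lam^2\int\chi_kQ_l^3Q_n=\delta_{kl}I(z_{l-n})+O(g^5).$$
The sum thus equals $\sum_{n\ne k}I(z_{k-n})(\alpha_{0,k}-\alpha_{0,n})+O(g^5|\alpha_0|)$. If $n$ is not a nearest neighbor of $k$, then $z_{k-n}\ge\sqrt2\,z$ and $I(z_{k-n})\lesssim g^5$. This gives \eqref{flux} and ends the proof of Lemma \ref{lembreak}.

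\subsection{The invariant cone}

Fix an orthonormal basis of eigenvectors $e$ of $\mathcal D$. If $e$ is not constant, write its eigenvalue as $\omega^4$ with $\omega>0$. For the constant eigenvector set $\omega=1/\log s$. Let
$$v_e=\Big(\alpha_0\cdot e,\ -\frac{2\alpha_1\cdot e}{\omega g},\ \frac{2\alpha_4\cdot e}{(\omega g)^2},\ \frac{2\ell\cdot e}{(\omega g)^3}\Big)\in\RR^4,\qquad v_-=\frac12(1,-1,1,-1).$$
Let $\Xi\in\RR^{K-1}$ collect the products $v_e\cdot v_-$ for the non constant $e$. Let $\Theta$ collect the remaining coordinates, namely the projections of these $v_e$ onto $v_-^\perp$, the vector $v_e$ for the constant $e$, and
$$g^{-1/2}(\alpha_2,\alpha_3),\qquad g^{-2}(\alpha_5,\alpha_6),\qquad g^{-5/2}H^{1/2}.$$

\begin{lemma}[Backward invariance and decay]\label{lemcone}
Assume \eqref{boot}, $w\neq0$ and $|\Theta(s_1)|\le\frac14|\Xi(s_1)|$. Then for some $c_1>0$ and all $s\in[s_0,s_1]$,
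\be\label{decay}
\|w(s)\|_\lam\lesssim|\Xi(s_0)|\exp\Big(-c_1\int_{s_0}^sg\Big).
\ee
\end{lemma}

\pf{Lemma \ref{lemcone}}

\step1{Differential inequalities.}

Let $\Pi=|\Xi|+|\Theta|$. By definition,
$$|\alpha_0|\lesssim\Pi,\qquad\sum_{j=1}^6|\alpha_j|\lesssim g^{1/2}\Pi,\qquad|\ell|\lesssim g^3\Pi,\qquad H^{1/2}\le g^{5/2}\Pi .$$
Then \eqref{ell} and \eqref{boot} give $|\alpha_7|\lesssim g^3\Pi$ and $\|w\|_\lam\lesssim\Pi$. In particular $\Pi>0$. The right hand sides of \eqref{ell} and \eqref{flux} are $O(g^{3.8}\Pi)$ and $O(g^{4.3}\Pi)$ respectively.

Let $\mathcal S(v_1,v_2,v_3,v_4)=(v_2,v_3,v_4,v_1)$. For non constant $e$, Lemma \ref{lembreak} gives
$$\dot v_e=\omega g\,\mathcal Sv_e+O(h_1\Pi),\qquad h_1=\frac g{\log s}+g^{-5/2}h .$$
It also shows that the derivatives of all the other coordinates are $O(h_1\Pi)$. By \eqref{eqwb}, the integral of $h_1$ over a unit interval is $o(g)$.

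The matrix $\mathcal S$ is orthogonal with eigenvalues $\pm1,\pm i$, and $\mathcal Sv_-=-v_-$. So $v_-^\perp$ is invariant, and $\mathcal Sv\cdot v\ge0$ on it. Let $2c_1$ be the smallest $\omega$ among the non constant $e$. Then
$$\frac{d|\Xi|}{ds}\le-2c_1g|\Xi|+Ch_1\Pi,\qquad\frac{d|\Theta|}{ds}\ge-Ch_1\Pi .$$

\step2{Conclusion.}

Let $\xi=|\Theta|/|\Xi|$. As long as $\xi\le1$ on $[s,s_1]$, we have $\dot\xi\ge2c_1g\xi-4Ch_1$. Hence, for $s_0$ large,
$$\xi(s)\le\frac14+4C\int_s^{s_1}h_1(s')\exp\Big(-2c_1\int_s^{s'}g\Big)ds'\le\frac12 .$$
So $\xi\le1$ on all of $[s_0,s_1]$. Then $\frac d{ds}\log|\Xi|\le-2c_1g+2Ch_1$, and \eqref{decay} follows. This proves Lemma \ref{lemcone}.

\subsection{Proof of Theorem \ref{thbreak}}

\

\step1{Choice of the final data.}

Fix a non constant eigenvector $e$, with eigenvalue $\omega^4$. For $s_1>s_0$ and $\epsilon>0$, we prescribe at $s=s_1$
$$(\alpha_0,\alpha_1,\alpha_4,\alpha_7)=\epsilon\Big(e,\ \frac{\omega g}2e,\ \frac{(\omega g)^2}2e,\ -\frac{(\omega g)^3}2e\Big),$$
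and take the other $\alpha_j$ and $w^\perp$ equal to zero. If \eqref{boot} holds at $s_1$, then \eqref{ell} gives $|\Xi(s_1)|=(2+o(1))\epsilon$ and $|\Theta(s_1)|=o(\epsilon)$. The cone condition of Lemma \ref{lemcone} is thus satisfied.

Let $A>0$. Call $\epsilon$ admissible if the backward solution exists on $[s_0,s_1]$, satisfies \eqref{boot}, and has $|\Xi(s_0)|\le A$. Let $\epsilon_1$ be the supremum of the $\epsilon$ such that all of $(0,\epsilon]$ is admissible. By continuity of the flow, $\epsilon_1>0$.

Since $\int_{s_0}^sg=s^{1/2+o(1)}$, there is $A_0$, independent of $s_1$, with the following property. For $A\le A_0$ and admissible $\epsilon$, \eqref{decay} implies $\|w\|_\lam\le\frac12s^{-8}$. Hence $\epsilon_1$ is finite and admissible. By maximality, the corresponding solution has $|\Xi(s_0)|=A$.

\step2{The limit.}

Let $s_1\to+\infty$ along a sequence, and let $t_0$ be the time which corresponds to $s_0$. By \eqref{tail}, \eqref{tailP}, \eqref{improved} and \eqref{decay}, the values at $t_0$ of the solutions just constructed are bounded in $\Sigma$. As in the proof of Proposition \ref{propexist}, a subsequence converges to a solution $u_A\in\mathcal C([t_0,+\infty),\Sigma)$, strongly in $H^{1/2}$ and weakly in $H^1$ at each time.

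The bound \eqref{decay} passes to the limit. Since $s=t^{1+o(1)}$, it gives
$$\|u_A(t)-U(t)\|_{H^1}\lesssim e^{-t^{1/3}}.$$
The vector $\Xi(s_0)$ depends continuously on $u(t_0)\in L^2$, so $|\Xi(s_0)|=A$ for $u_A$. The solutions $u_A$ are therefore pairwise distinct. If $u_A$ were invariant under $R$, then $\alpha_{j,k}$ and $\ell_k$ would not depend on $k$, and $\Xi$ would vanish. This ends the proof of Theorem \ref{thbreak}.

\section*{Appendix A: Proof of Proposition \ref{propvar}}

Let $t_n\to T$ and $v_n=\lam(t_n)u(t_n,\lam(t_n)\cdot)$. Then $\|\nabla v_n\|_{L^2}=1$ and $E(v_n)\to0$, so that $\|v_n\|_{L^4}^4\to2$. For any bounded sequence of $H^1(\RR^2)$ with these two properties, the compactness theorem of Hmidi and Keraani \cite{HK} provides points $x_n$ such that, along a subsequence,
$$v_n(\cdot+x_n)\rightharpoonup v\quad\text{in }H^1,\qquad M(v)\ge M_0 .$$
Since $v_n\rightharpoonup0$, we have $|x_n|\to+\infty$. By equivariance, the same profile appears around each of the points $R^kx_n$, and these points move away from one another. Let
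$$w_n=v_n-\sum_ke^{ik\theta}v(R^{-k}\cdot-x_n).$$
Then $M(v_n)=KM(v)+M(w_n)+o(1)$, and the same decoupling holds for the gradients. As $M(v_n)\le KM_0$, we get $M(v)=M_0$ and $w_n\to0$ in $L^2$, hence also in $L^4$. Therefore
$$KE(v)+\tfrac12\|\nabla w_n\|_{L^2}^2\to0 .$$
Both terms are nonnegative. So $w_n\to0$ in $H^1$, and $v$ is $Q$ up to phase, scaling and translation. The sequence $t_n$ was arbitrary, and \eqref{necklace} follows.

\end{document}
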